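\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\pd}{pd}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\SHom}{\mathcal{H}\mathit{om}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

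\begin{document}

\title[The Buchweitz--Greuel--Schreyer bound for semistable bundles]{The Buchweitz--Greuel--Schreyer bound holds up to a polynomial factor for semistable bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset \PP^h$ be a smooth hypersurface of degree $d$ and $\cE$ a non-split arithmetically Cohen--Macaulay bundle on $X$. Buchweitz, Greuel and Schreyer conjectured that $\cE$ has rank at least $2^{\fl{h/2}-1}$, so that its module of sections needs at least $2^{\fl{h/2}}$ generators. We prove, in any characteristic, that if $\cE$ is semistable or simple, then at least $2^{\fl{h/2}}/(3h^6)$ generators are needed and the rank is at least $2^{\fl{h/2}}/(3dh^6)$. The exponential rate is optimal. We obtain similar bounds for maximal Cohen--Macaulay modules generated in a short range of degrees, and for complete intersections. The conjecture itself is not settled here.
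\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a standard graded polynomial ring over an algebraically closed field $k$. Let $f\in S$ be a nonzero form of degree $d\geq 2$ and put $R=S/(f)$. The following is the graded form of a conjecture of Buchweitz, Greuel and Schreyer \cite{BGS}; see also \cite{Er2,BW}.

\begin{conj}\label{conj}
Suppose that the singular locus of $R$ has codimension $h\geq 2$ in $\Spec R$. Then every non-free graded maximal Cohen--Macaulay $R$-module has rank at least $2^{\fl{h/2}-1}$. In particular, every such module needs at least $2^{\fl{h/2}}$ generators.
\end{conj}

The second assertion follows from the first, applied to the module and to its syzygy. It is a bound on the size of matrix factorizations of $f$. When $X=\Proj R$ is a smooth hypersurface in $\PP^h$, the modules in question correspond to the arithmetically Cohen--Macaulay (ACM) bundles on $X$ which are non-split, that is, not sums of line bundles $\OO_X(j)$.

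Conjecture \ref{conj} holds for quadrics \cite{Kn,BEH}, and Erman \cite{Er2} proved it for the generic polynomial of given degree and strength. Bundles of rank two and three are treated in \cite{Kl,MRR,Tr}. For an arbitrary form, the best published bound known to us is that of Bruns \cite{Br}, which is linear in $h$. This is so even for Ulrich bundles, which are semistable; see \cite{BES}.

We show that the predicted exponential rate is correct for all semistable bundles and all simple bundles. Write $\mu(M)$ for the minimal number of generators of a module $M$, and $\Gamma_*(\cE)=\bigoplus_j H^0(\cE(j))$.

\begin{thm}\label{thmA}
Let $X\subset\PP^h$, $h\geq 3$, be a smooth hypersurface of degree $d$. Let $\cE$ be a non-split ACM bundle on $X$ with $\Hom(\cE,\cE(-1))=0$; for instance, $\cE$ may be slope semistable or simple. Then
\[
\mu(\Gamma_*(\cE))\geq \frac{2^{\fl{h/2}}}{3h^6}\qquad\text{and}\qquad \rank\cE\geq \frac{2^{\fl{h/2}}}{3dh^6}.
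\]
\end{thm}

The first bound does not involve the degree. There is also a statement for arbitrary modules over arbitrary hypersurfaces, in which the loss is governed by the degrees of the generators.

\begin{thm}\label{thmB}
Let $M$ be a non-free graded maximal Cohen--Macaulay $R$-module whose non-free locus has codimension $h\geq2$ in $\Spec R$. Suppose that the degrees of the minimal generators of $M$ lie in an interval of length $\delta$ and in at most $\nu$ residue classes modulo $d$. Put $w=2+\lceil 2\delta/d\rceil$. Then
\[
\mu(M)\geq \frac{2^{\fl{h/2}}}{(\nu h^4)^{w/2}}.
\]
In particular, $\mu(M)\geq 2^{\fl{h/2}}/h^4$ if $M$ is generated in one degree.
\end{thm}

The non-free locus lies in the singular locus, so the number $h$ here is at least the one in Conjecture \ref{conj}. For fixed $d$, the theorem gives $\rank M\geq 2^{(1/2-o(1))h}$ whenever $\delta=o(h/\log h)$. It also yields the same rate in higher codimension.

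\begin{cor}\label{corCI}
Let $X\subset \PP^h$ be a smooth complete intersection of dimension at least two, defined by forms of degrees $d_1,\dots,d_c\geq 2$. Put $D=\prod d_i$ and $\Sigma=\sum d_i$. If $\cE$ is a non-split ACM bundle on $X$ with $\Hom(\cE,\cE(-1))=0$, then
\[
\rank \cE\geq \frac{2^{\fl{h/2}}}{2^{c-1}D\,(Dh^4)^{1+\Sigma/2}}.
\]
\end{cor}

These results fall short of Conjecture \ref{conj} in two ways. They lose a polynomial factor, so they have content only for large $h$. They also say nothing about modules whose generators are spread over an interval of length comparable to $hd$.

The proofs follow the identity map through the endomorphism complex of a matrix factorization, after twisting by a suitable line bundle on a finite cover. The method of testing a free complex against line bundles from a product of projective lines is due to Eisenbud and Schreyer \cite{ES}, and was extended to general complexes by Eisenbud and Erman \cite{EE}. Erman \cite{Er1} used their theory to bound the Betti numbers of modules of small regularity, which is the closest precedent for Theorem \ref{thmB}. The use of Frobenius as a substitute for Ulrich sheaves comes from Ma \cite{Ma} and Iyengar, Ma and Walker \cite{IMW}. Bounding the rank of a complex by way of its tensor square goes back at least to Walker \cite{Wa}.

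Section \ref{prelim} collects the background. The results above are proved in Section \ref{main}, and Section \ref{open} discusses what separates them from the conjecture.

\section{Notation and preliminary results}\label{prelim}

All modules are finitely generated and graded. Points of schemes need not be closed, and $\cE(x)$ denotes the fiber of a sheaf $\cE$ at a point $x$. If a sheaf $\cL$ is given as a direct sum of line bundles $\OO(-e)$, we call the integers $e$, counted with multiplicity, the \emph{degrees} of $\cL$. For a real number $t$ we write $\cL^{\leq t}$ for the sum of those summands with $e\leq t$, and we define $\cL^{<t}$ similarly.

\subsection{Matrix factorizations}\label{mf}
Let $M\neq0$ be a maximal Cohen--Macaulay $R$-module without free summands, and let $r=\mu(M)$. By \cite{Ei} there are graded free $S$-modules $F_0,F_1$ of rank $r$ and homogeneous maps
\[
F_0(-d)\xrightarrow{\ \psi\ }F_1\xrightarrow{\ \varphi\ }F_0
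\]
with $M=\coker\varphi$ and $\varphi\psi=\psi\varphi=f\cdot\mathrm{id}$, all of whose nonzero entries have positive degree. Reducing modulo $f$ and repeating gives a minimal exact complex of free $R$-modules, infinite in both directions. Let $(\cF,\partial)$ be the associated complex of sheaves on $X=\Proj R$, so that $\cF_{i+2}=\cF_i(-d)$. For every $t$ the sheaves $\cF_i^{\leq t}$ form a subcomplex $\cF^{\leq t}$.

The fiber $\cF(x)$ computes $\Tor^{\OO_{X,x}}(\widetilde M_x,k(x))$ in positive degrees. It is therefore exact if and only if $\widetilde M$ is free at $x$.

We always shift $M$ so that its lowest generator has degree $0$, and we put
\[
b=d/2 .
\]
Suppose that the degrees of $\cF_0$ lie in $[0,\delta]$. No column of $\varphi$ and no row of $\psi$ is zero, so the degrees of $\cF_1$ lie in $(0,\delta+d)$. Thus
\begin{equation}\label{degrees}
-b<e-ib<\delta+b\qquad\text{for every degree $e$ of $\cF_i$.}
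\end{equation}

Let $R'$ be a quotient of $R$ by at most $\dim R$ general linear forms. Then $M'=M\otimes_RR'$ is maximal Cohen--Macaulay without free summands, and it is given by the restricted factorization. In particular it has the same generator degrees as $M$. Taking $R'$ Artinian shows that $r\leq d\rank M$ when $R$ is a domain. If $V=\Proj R'$ has positive dimension, then $\Gamma_*(\widetilde{M'})=M'$, $\Gamma_*(\OO_V)=R'$, and $H^i_*(\OO_V)=0$ for $0<i<\dim V$.

\subsection{The endomorphism complex}\label{endo}
Assume now that $\widetilde M$ is locally free on $X$. Set
\[
\cA_j=\SHom(\cF_0,\cF_j)\oplus\SHom(\cF_1,\cF_{j+1}).
\]
We view a local section of $\cA_j$ as a periodic map $\cF\to\cF$ raising the index by $j$. The differential $\sigma\mapsto\partial\sigma-(-1)^j\sigma\partial$ makes $\cA$ a complex, and the identity is a cycle $1\in H^0(\cA_0)$. Each $\cA_j$ is a sum of $2r^2$ line bundles, the summand $\SHom(\OO(-e),\OO(-e'))$ having degree $e'-e$.

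For $x\in X$ the exact complex of vector spaces $\cF(x)$ has a periodic contraction $\sigma$. Every cycle $\tau$ of $\cA(x)$ is then the boundary of $\sigma\tau$, so $\cA(x)$ is exact.

Given $\varepsilon>0$, call a periodic contraction $\sigma$ of $\cF(x)$ \emph{$\varepsilon$-short} if it lies in $\cA_1^{<\varepsilon}(x)$. Such a contraction satisfies
\begin{equation}\label{short}
\sigma\big(\cF_i^{\leq t}(x)\big)\subseteq \cF_{i+1}^{<t+\varepsilon}(x)\qquad\text{for all $i$ and $t$.}
\end{equation}
Let $Z_\varepsilon\subseteq X$ be the set of points at which no $\varepsilon$-short contraction exists. Equivalently, $x\in Z_\varepsilon$ when $1$ is not in the image of $\cA_1^{<\varepsilon}(x)\to\cA_0(x)$. This compares the ranks of two maps of vector bundles, so $Z_\varepsilon$ is constructible.

\subsection{Line bundles on products of projective lines}
For $z\in\mathbb Q^N$ and a positive integer $q$, write $\OO(\fl{qz})$ for the line bundle $\OO(\fl{qz_1},\dots,\fl{qz_N})$ on $(\PP^1)^N$.

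\begin{lem}\label{asymp}
Let $Y$ be integral and let $g\colon Y\to(\PP^1)^N$ be finite and surjective of degree $u$. Fix $z\in\mathbb Q^N$. If exactly $i$ coordinates of $z$ are negative, then
\[
h^i\big(Y,g^*\OO(\fl{qz})\big)=u\,|z_1\cdots z_N|\,q^N+O(q^{N-1}),
\]
and all other cohomology groups have dimension $O(q^{N-1})$.
\end{lem}

\begin{proof}
For large $a$ there is an injection $\OO(-a,\dots,-a)^u\to g_*\OO_Y$ whose cokernel $\mathcal C$ has support of dimension less than $N$. Each $\OO(\fl{qz})$ is a power of one fixed line bundle, with exponent at most $q$, tensored with one of finitely many line bundles. Hence all cohomology groups of $\mathcal C\otimes\OO(\fl{qz})$ have dimension $O(q^{N-1})$; see \cite[Proposition 1.31]{De}. The projection formula and the K\"unneth formula give the result.
\end{proof}

\section{Main results}\label{main}

We begin with an inequality that has nothing to do with hypersurfaces.

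\begin{prop}\label{key}
Let $Z$ be an integral closed subscheme of a projective space over $k$, of dimension $N\geq1$ and with generic point $\eta$. Let $\cA$ be a complex on $Z$ whose terms are finite sums of line bundles $\OO_Z(-e)$ and whose fibers are all exact. Suppose that $\varepsilon>0$ and that $v\in H^0(\cA_0)$ is a cycle with $v(\eta)$ not in the image of $\cA_1^{<\varepsilon}(\eta)$.

Let $0<e_1\leq\dots\leq e_N$ be rational numbers with $e_1\leq\varepsilon$. Put $e_{N+1}=\infty$ and $P(e)=\prod_{l=1}^N|e_l-e|$. Then
\[
P(0)\leq\sum_{i=1}^N\ \sum_{\substack{e\text{ a degree of }\cA_{i+1}\\ e_i<e<e_{i+1}}}P(e).
\]
\end{prop}

\begin{proof}
Suppose first that $k$ has characteristic $p>0$. Choose a finite linear projection $Z\to\PP^N$. Multiplication of binary forms defines a finite surjection $(\PP^1)^N\to\PP^N$, under which $\OO(1)$ pulls back to $\OO(1,\dots,1)$. Let $Y$ be a reduced irreducible component of $Z\times_{\PP^N}(\PP^1)^N$ that dominates $Z$. The projection $g\colon Y\to(\PP^1)^N$ is finite and surjective, say of degree $u$.

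For $q$ a power of $p$, let $\pi_q\colon Y\to Z$ be the absolute $q$-th power Frobenius of $Y$ followed by the other projection. Then $\pi_q^*\OO_Z(1)=g^*\OO(q,\dots,q)$. Put
\[
\cL=g^*\OO(\fl{qe_1},\dots,\fl{qe_N}),\qquad \cB=\pi_q^*\cA\otimes\cL .
\]
The complex $\cB$ has exact fibers, so it is exact. A summand of $\cA_j$ of degree $e$ gives the summand $g^*\OO(\fl{qz})$ of $\cB_j$, where $z_l=e_l-e$.

Let $\cK_i=\ker(\cB_i\to\cB_{i-1})$ and let $C$ be the cokernel of $H^0(\cB_1)\to H^0(\cK_0)$. The exact sequences $0\to\cK_{i+1}\to\cB_{i+1}\to\cK_i\to0$ show that $\dim C\leq h^1(\cK_1)$ and that $h^i(\cK_i)\leq h^i(\cB_{i+1})+h^{i+1}(\cK_{i+1})$. Therefore
\begin{equation}\label{upper}
\dim C\leq\sum_{i=1}^N h^i(\cB_{i+1}).
\end{equation}

For a lower bound write $\cB_1=\cB'\oplus\cB''$, where $\cB'$ comes from $\cA_1^{<\varepsilon}$ and $\cB''$ from the remaining summands. Let $s\in H^0(\cL)$ be nonzero. At the generic point of $Y$, the section $\pi_q^*v\otimes s$ is not in the image of $\cB'$: indeed $s$ does not vanish there, and the hypothesis on $v(\eta)$ is preserved by field extensions. So $H^0(\cL)$ injects into the cokernel of $H^0(\cB')\to H^0(\cK_0)$, and
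\begin{equation}\label{lower}
\dim C\geq h^0(\cL)-h^0(\cB'').
\end{equation}

Every summand of $\cB''$ has $z_1\leq0$, so $h^0(\cB'')=O(q^{N-1})$ by Lemma \ref{asymp}. The same lemma gives $h^0(\cL)=uP(0)q^N+O(q^{N-1})$. It also shows that a degree $e$ of $\cA_{i+1}$ contributes $uP(e)q^N+O(q^{N-1})$ to $h^i(\cB_{i+1})$ if $e_i<e<e_{i+1}$, and $O(q^{N-1})$ otherwise. Combine \eqref{upper} and \eqref{lower}, divide by $uq^N$, and let $q\to\infty$.

Now let $k$ have characteristic zero. The argument above uses only finitely many terms of $\cA$. These terms, the scheme $Z$ and the section $v$ are defined over a finitely generated subring $\Lambda\subset k$. After inverting a nonzero element of $\Lambda$, we may assume the following for every geometric fiber over $\Spec\Lambda$: it is integral of dimension $N$; the complex has exact fibers on it in the relevant range; and the generic ranks of $\cA_1^{<\varepsilon}\to\cA_0$ and $\cA_1^{<\varepsilon}\oplus\OO\cdot v\to\cA_0$ are the same as on $Z$. The degrees do not change, so the inequality follows from the fiber over a closed point.
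\end{proof}

From now on $M$ is as in Subsection \ref{mf}, $\dim R=h$, and $\widetilde M$ is locally free on $X$, unless stated otherwise. We use the notation $r,b,\cF,\cA,Z_\varepsilon$ of Section \ref{prelim}.

\begin{cor}\label{count}
Let $w\geq2$ and $\nu\geq1$ be integers with $h\geq2w+2$. Assume:
\begin{enumerate}
\item $|e-jb|<wb$ for every $j$ and every degree $e$ of $\cA_j$;
\item $\dim Z_{b/\nu}\geq h-w-1$.
\end{enumerate}
Then $r\geq 2^{\fl{h/2}}(\nu h^4)^{-w/2}$.
\end{cor}

\begin{proof}
Put $m=\fl{h/2}-w-1\geq0$, $\kappa=m+w$ and $N=2m+w$. Since $N\leq h-w-2$, the constructible set $Z_{b/\nu}$ contains the generic point of an integral closed subscheme $Z$ of dimension $N$. We apply Proposition \ref{key} to $\cA|_Z$ with $v=1$, $\varepsilon=b/\nu$ and
\[
e_i=\begin{cases} b/\nu & 1\leq i\leq w,\\ (i-w)b & w<i\leq\kappa,\\ (i+1+w)b&\kappa<i\leq N.\end{cases}
\]

Only the index $i=\kappa$ contributes to the sum. For $i<w$ the interval $(e_i,e_{i+1})$ is empty. For $w\leq i<\kappa$ every degree of $\cA_{i+1}$ exceeds $(i+1-w)b=e_{i+1}$, by (1). For $i>\kappa$ every degree of $\cA_{i+1}$ is less than $(i+1+w)b=e_i$.

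A degree of $\cA_{\kappa+1}$ has the form $e=(\kappa+1+y)b$ with $|y|<w$. Each of the first $w$ factors of $P(e)$ is at most $(m+2w+1)b$. For $1\leq j\leq m$, the factors with indices $\kappa+1-j$ and $\kappa+j$ have product
\[
(j+w+y)(j+w-y)b^2\leq (j+w)^2b^2 .
\]
Hence
\[
P(e)\leq b^N(m+2w+1)^w\Big(\frac{\kappa!}{w!}\Big)^2,\qquad\text{while}\qquad P(0)=\frac{b^N}{\nu^{w}}\cdot\frac{m!\,(2\kappa+1)!}{(m+2w+1)!}.
\]
As $\cA_{\kappa+1}$ has rank $2r^2$, we obtain
\[
2r^2\geq\frac{(w!)^2}{\nu^w}\cdot\frac{(2\kappa+1)!}{(\kappa!)^2}\cdot\frac{m!}{(m+2w+1)!\,(m+2w+1)^w}.
\]
Now $(w!)^2\geq4$, $(2\kappa+1)\binom{2\kappa}{\kappa}\geq4^\kappa$, $\kappa+1=\fl{h/2}$ and $m+2w+1\leq h$. So
\[
r^2\geq\frac{4^{\fl{h/2}}}{2\nu^wh^{3w+1}}\geq\frac{4^{\fl{h/2}}}{(\nu h^4)^w},
\]
where the last step uses $2h\leq h^w$.
\end{proof}

It remains to find large subvarieties along which there is no short contraction. We give two criteria.

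\begin{prop}\label{gap}
Suppose that the degrees of $\cF_0$ lie in $[0,\delta]$. Let $w\geq 2+\delta/b$ be an integer with $h\geq w+1$. Suppose that $\varepsilon>0$ and that some real number $t$ is at distance at least $\varepsilon$ from every degree of every $\cF_i$ with $i$ even. Then $\dim Z_\varepsilon\geq h-w-1$.
\end{prop}

\begin{proof}
We claim that $\cF^{\leq t}(x)$ is exact when $x\notin Z_\varepsilon$. Let $\sigma$ be an $\varepsilon$-short contraction of $\cF(x)$. If $\sigma$ did not preserve $\cF^{\leq t}(x)$, it would have a nonzero component from a summand of degree $e$ to one of degree $e'$, with $e\leq t<e'<e+\varepsilon$. Both $e$ and $e'$ would be at distance less than $\varepsilon$ from $t$. This is impossible, because one of the two summands has even index. So $\sigma$ contracts $\cF^{\leq t}(x)$, and the claim follows.

Suppose that $\dim Z_\varepsilon<h-w-1$. Then a general linear section $V=\Proj R'$ of $X$ of dimension $w$ misses $Z_\varepsilon$, and $\cF^{\leq t}$ is exact on $V$. Let $\alpha$ be the largest integer such that $\cF_i^{\leq t}=\cF_i$ for all $i\leq\alpha$. Let $\beta$ be the largest integer with $\cF_\beta^{\leq t}\neq0$. On $V$ we get an exact sequence
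\[
0\to\cF_\beta^{\leq t}\to\dots\to\cF_{\alpha+1}^{\leq t}\to\cK\to0,\qquad \cK=\ker(\cF_\alpha\to\cF_{\alpha-1}).
\]
By \eqref{degrees} we have $(\beta-1)b<t<(\alpha+2)b+\delta$. So the length $\beta-\alpha-1$ of this resolution is less than $w$.

Since $H^i_*(\OO_V)=0$ for $0<i<w$, the sequence stays exact under $\Gamma_*$. Thus $\Gamma_*(\cK)$ has a finite free resolution over $R'$. But $\Gamma_*(\cK)$ is a shift of $M\otimes_RR'$ or of its first syzygy, and these have infinite minimal resolutions. This is a contradiction.
\end{proof}

\begin{prop}\label{nogap}
Suppose that $X$ is smooth, that $h\geq3$, and that all degrees of $\cF_1$ are at most $d$. If $M$ has a minimal generator of degree greater than $d/2$, then $\dim Z_{d/4}\geq h-3$.
\end{prop}

\begin{proof}
Put $\varepsilon=d/4$. If the conclusion fails, a general linear section $V=\Proj R'$ of dimension two is smooth and misses $Z_\varepsilon$. We work on $V$. Put $M'=M\otimes_RR'$ and identify $\cE=\widetilde{M'}$ with the image of $\cF_0\to\cF_{-1}$, which is a subbundle. Let $x\in V$ and let $\sigma$ be an $\varepsilon$-short contraction of $\cF(x)$. We draw three conclusions from \eqref{short}.
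\begin{enumerate}
\item The degrees of $\cF_{-1}$ are at most $0$. Hence $\cE(x)=\partial\sigma(\cE(x))$ is contained in $\partial(\cF_0^{\leq\varepsilon}(x))$.
\item The degrees of $\cF_2$ are at least $d>3\varepsilon$. Hence $\sigma$ kills $\cF_1^{\leq2\varepsilon}(x)$, so $\sigma\partial$ is the identity on that space and $\partial$ is injective on it.
\item If $a\in\cF_0^{\leq\varepsilon}(x)$ and $\partial a=0$, then $a=\partial\sigma a$ lies in $\partial(\cF_1^{\leq2\varepsilon}(x))$.
\end{enumerate}

By (1), the maps $\cF_0^{\leq\varepsilon}\to\cE$ and $\cF_0^{\leq2\varepsilon}\to\cE$ are surjective. Their kernels $\cK\subseteq\cK'$ are subbundles of $\cF_0$. By (2), $\cL=\partial(\cF_1^{\leq2\varepsilon})$ is a subbundle of $\cF_0$ isomorphic to $\cF_1^{\leq2\varepsilon}$, and $\cL\subseteq\cK'$. By (3), the map of vector bundles $\cK\to\cF_0/\cL$ vanishes at every point of the reduced scheme $V$. Therefore $\cK\subseteq\cL\subseteq\cK'$.

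As $H^1_*(\OO_V)=0$, the map $H^1_*(\cK)\to H^1_*(\cK')$ factors through $H^1_*(\cL)=0$. On the other hand, this map is the natural surjection
\[
M'/R'M'_{\leq\varepsilon}\longrightarrow M'/R'M'_{\leq2\varepsilon}.
\]
So $M'$, and hence $M$, is generated in degrees at most $2\varepsilon=d/2$. This contradicts the hypothesis.
\end{proof}

We can now prove the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{thmB}]
Removing the free summands of $M$ does not change $h$ and does not increase $\mu(M)$, $\delta$ or $\nu$. After cutting by general linear forms we may assume that $\dim R=h$ and that $\widetilde M$ is locally free on $X$. If $h\leq2w+1$ the asserted bound is at most $1$, so assume $h\geq2w+2$.

By \eqref{degrees}, a degree $e$ of $\cA_j$ satisfies $|e-jb|<\delta+2b\leq wb$. The degrees of the $\cF_i$ with $i$ even occupy at most $\nu$ points of the circle $\mathbb R/d\mathbb Z$. Hence some $t$ is at distance at least $d/(2\nu)=b/\nu$ from all of them. Proposition \ref{gap} gives $\dim Z_{b/\nu}\geq h-w-1$, and Corollary \ref{count} applies.
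\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
A semistable bundle has no nonzero map to $\cE(-1)$, by comparison of slopes. Neither has a simple one, since the product of such a map with a linear form would be a non-scalar endomorphism.

The hypothesis passes to direct summands, so we may assume that $M=\Gamma_*(\cE)$ has no free summand. We may also assume $h\geq8$, since otherwise the bounds are less than $1$.

Let $a$ be a degree of $\cF_1$. The corresponding row of $\psi$ is not divisible by $f$, for otherwise $\psi\varphi=f\cdot\mathrm{id}$ would force $\varphi$ to have a unit entry. This row therefore defines a nonzero map $\cE\to\OO_X(d-a)$. A generator of $M$ of degree $0$ defines an injection $\OO_X\to\cE$. Composing, we get a nonzero map $\cE\to\cE(d-a)$, whence $a\leq d$.

So the degrees of $\cF_1$ lie in $(0,d]$. No row of $\varphi$ is zero, so those of $\cF_0$ lie in $[0,d)$. Consequently $-b<e-ib<2b$ for every degree $e$ of $\cF_i$, and condition (1) of Corollary \ref{count} holds with $w=3$.

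We check condition (2) with $\nu=2$, so that $b/\nu=d/4$. If $M$ is generated in degrees at most $d/2$, it follows from Proposition \ref{gap} with $\delta=d/2$ and $t=3d/4$. Otherwise it follows from Proposition \ref{nogap}. Hence
\[
\mu(M)\geq\frac{2^{\fl{h/2}}}{(2h^4)^{3/2}}\geq\frac{2^{\fl{h/2}}}{3h^6}.
\]
The bound on the rank follows from $\mu(M)\leq d\rank M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corCI}]
Let $S$ be the coordinate ring of $\PP^h$, with irrelevant ideal $\mathfrak m$, and let $A=S/I$ be that of $X$. Let $L=\Gamma_*(\cE)$, shifted to begin in degree $0$, and put $s=\rank\cE$. The module $L$ is free of rank $Ds$ over a linear Noether normalization $T$ of $A$, and duality gives
\[
\Hom_A(L,A)\cong\Hom_T(L,T)(c-\Sigma).
\]
As in the previous proof, $\Hom_A(L,A)$ vanishes in negative degrees. So $L/T_+L$ is concentrated in degrees $[0,\Sigma-c]$. Let $G$ be the minimal $S$-free resolution of $L$. Its graded Betti numbers are those of $L/T_+L$ over a polynomial ring in $c$ variables. The Koszul complex then shows that $G_i$ has rank at most $\binom ciDs$ and is generated in degrees $[i,\Sigma-c+i]$.

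The classes in $\PP(I/\mathfrak mI)$ of those $f$ for which $L_{\mathfrak m}$ has infinite projective dimension over $S_{\mathfrak m}/(f)$ form a closed set. This set is nonempty because $\pd_AL=\infty$; see \c{}\cite[Section 2]{AB}. It is stable under the action of $k^\times$ defined by the grading, so it contains a fixed point. Thus there is a form $f\in I$, of degree $d\in\{d_1,\dots,d_c\}$, such that $\pd_RL=\infty$ for $R=S/(f)$.

The construction in \cite[Section 7]{Ei} gives an $R$-free resolution of $L$ whose tail comes from a matrix factorization with
\[
F_0=\bigoplus_jG_{2j}(jd).
\]
This module has rank at most $2^{c-1}Ds$, and its generators have degrees in $[-cd/2,\Sigma-c]$. Let $M$ be the cokernel of the factorization. Up to shift and free summands, $M$ is a high syzygy of $L$ over $R$, so it is not free. It is locally free on $\Proj R$, because $\cE$ is locally free on $X$ and $A$ is a quotient of $R$ by a regular sequence.

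Theorem \ref{thmB} therefore applies to $M$, with $\nu\leq d\leq D$ and $2\delta/d\leq\Sigma$. It gives
\[
2^{c-1}Ds\geq\mu(M)\geq 2^{\fl{h/2}}(Dh^4)^{-1-\Sigma/2}.\qedhere
\]
\end{proof}

\begin{rmk}
The factor $2^{\fl{h/2}}$ in Theorems \ref{thmA} and \ref{thmB} cannot be replaced by a larger exponential. Take $f=\sum_{i=1}^m(x_i^a-y_i^a)(x_i^a+y_i^a)$, with $m\geq2$ and $2a$ invertible in $k$, so that $h=2m-1$. The tensor product of the evident factorizations of the summands, as in \cite{BGS}, has size $2^{m-1}=2^{\fl{h/2}}$. Its cokernel is generated in one degree, and so has no nonzero endomorphism of negative degree.
\end{rmk}

\section{Open questions}\label{open}

The main restriction in Theorem \ref{thmB} is the dependence on $\delta$.

\begin{ques}\label{q1}
Does a bound of the form $\mu(M)\geq2^{h/2-o(h)}$ hold for all non-free graded maximal Cohen--Macaulay modules over hypersurfaces of a fixed degree?
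\end{ques}

In characteristic zero, a positive answer would give the exact bound on generators in Conjecture \ref{conj} for smooth hypersurfaces of even dimension. Indeed, let $f$ be a smooth form in $n$ variables with a factorization of size $r$ without unit entries. The sum of $j$ copies of $f$ in disjoint variables is again smooth, and it has such a factorization of size $(2r)^j/2$. Letting $j\to\infty$ would give $2r\geq2^{n/2}$. Our theorems cannot be used in this way, because $\delta$ may grow linearly with $j$.

In Theorem \ref{thmA} the degree enters only when we pass from generators to rank. The inequality used there is an equality for Ulrich bundles, so a different argument is needed to answer the following.

\begin{ques}
Is there an absolute constant $C$ such that every non-split semistable ACM bundle on a smooth hypersurface in $\PP^h$, $h\geq3$, has rank at least $2^{h/2}/h^{C}$?
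\end{ques}

It would suffice to have a version of Proposition \ref{key} in which the rank of $\cA_{\kappa+1}$ is replaced by the rank of $\SHom(\cE,\cE)$, up to a factor polynomial in $h$. We do not know whether such a version holds.

\end{document}
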